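\documentclass{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Res}{Res}
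\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Idem}{Idem}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\fib}{fib}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Ell}{\mathcal{E}ll}
\newcommand{\Ab}{\mathcal{A}b}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\einfty}{\mathbb{E}_\infty}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\p}{\mathfrak{p}}

\begin{document}
\title{Family completion and stratification for the elliptic cohomology of compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

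\begin{abstract}
Let \(E\) be an oriented elliptic curve over an even, weakly periodic, noetherian \(\einfty\)-ring \(R\), and let \(G\) be any compact Lie group.
We construct a projective spectral scheme \(\X_G\) on which the \(G\)-equivariant elliptic cohomology of finite complexes is coherent.
We show that completion at a family of subgroups is algebraic completion along a subset of \(\X_G\), both for modules and as an isomorphism of pro-objects.
This is the elliptic form of the theorems of Atiyah--Segal and of Adams, Haeberly, Jackowski, and May.
When \(\pi_0R\) is regular we show that \(\X_G\) is the Balmer spectrum of the category of modules, and that its subsets classify the localizing tensor ideals.
We deduce the corresponding completion and classification theorems for \(G\)-equivariant topological modular forms.
\end{abstract}

\tableofcontents

\section{Introduction}

The equivariant \(K\)-theory of a compact Lie group \(G\) is governed by one noetherian scheme, the spectrum of the representation ring.
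Segal \cite{Seg68} showed that each of its points is supported at a conjugacy class of subgroups.
Atiyah and Segal \cite{AS69} identified the \(K\)-theory of a Borel construction with a completion along the points supported at the trivial subgroup.
Adams, Haeberly, Jackowski, and May \cite{AHJM88} did the same for every family of subgroups.

Ginzburg, Kapranov, and Vasserot \cite{GKV95} postulated that equivariant elliptic cohomology is governed in a similar way by a projective scheme, a moduli space of \(G\)-bundles on an elliptic curve.
Grojnowski \cite{Gro07} constructed such a theory over \(\cc\) for connected groups.
An integral theory was outlined by Lurie \cite{Lur09}, constructed by Gepner and Meier \cite{GM23}, and made genuine by Gepner, Linskens, and Pol \cite{GLP24}.
For an abelian group \(A\) it lives on the scheme \(\Hom(\widehat A,E)\) by design.
For a nonabelian group it is defined as an infinite limit over the abelian subgroups, and neither a scheme nor any finiteness is visible in the definition.

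For finite \(G\), Tokic \cite{Tok26} recently proved a family completion theorem for all tempered cohomology theories over a noetherian base, elliptic ones included.
It compares a family with an ideal in the coefficient ring.
No statement of this form can hold in positive dimension.
Already for the circle the fixed points are \(R\oplus\Sigma R\) \cite{GM23}, so that the augmentation ideal in \(\pi_0\) is zero.

In this paper we construct the missing projective scheme for every compact Lie group and prove the completion theorem on it.
We then show that, over a regular base, the scheme accounts for all tensor ideals of modules, and not only for those coming from families.

\subsection{Main results}

Fix an even, weakly periodic \(\einfty\)-ring \(R\) with \(\pi_0R\) noetherian, and an oriented elliptic curve \(E\) over \(R\).
Write \(R_G\) for the commutative algebra in \(G\)-spectra representing equivariant elliptic cohomology, and put \(\C_G=\Mod_{R_G}(\Sp_G)\).
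For an abelian group \(A\) put \(E_A=\Hom(\widehat A,E)\).

\begin{introthm}[Theorem~\ref{thm:scheme}]\label{A}
For every compact Lie group \(G\) there are a canonical nonconnective spectral scheme \(\X_G\) over \(R\), equal to \(E_G\) if \(G\) is abelian, and a symmetric monoidal functor \(\theta_G:\QCoh(\X_G)\to\C_G\) with right adjoint \(\EE\), with the following properties.
\begin{enumerate}
\item The underlying scheme of \(\X_G\) is projective over \(\pi_0R\). A homomorphism \(H\to G\) induces a morphism \(\X_H\to\X_G\), which is finite if the homomorphism is injective.
\item For every finite \(G\)-CW complex \(X\) the sheaves \(\Ell^q_G(X)=\pi_{-q}\EE(R_G\wedge DX_+)\) are coherent.
\item For every algebraically closed field \(k\) over \(\pi_0R\), the set of \(k\)-points is
\[\X_G(k)=\coprod_{(A)}\{\text{injective homomorphisms }\widehat A\to E(k)\}/N_G(A),\]
where \((A)\) runs over the conjugacy classes of abelian subgroups of \(G\).
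\end{enumerate}
\end{introthm}

For \(k=\cc\) the last set is \(\Hom(\zz^2,G)/G\), the set of flat \(G\)-bundles on a two-torus.
For \(G=SO(3)\) it is \(E(k)/\pm1\) together with one further point, which is absent in characteristic \(2\).
We make no claim about the scheme structure of \(\X_G\) in comparison with moduli spaces from geometric invariant theory.

Gepner and Meier have announced a sequel to \cite{GM23} on nonabelian groups, including finiteness results, the case of unitary groups, and descent to abelian subgroups on two generators; see \cite{Mei22} and \cite[§~3.3]{Tok26}.
We do not use these announcements, and we claim no priority where theorem~\ref{A} and section~\ref{ssec:line} overlap with them.
Our main results are the three theorems that follow.

By theorem~\ref{A}, each point of \(\X_G\) has a \emph{support}, a conjugacy class of abelian subgroups.
For a family \(\F\), let \(Z(\F)\) be the set of points with support in \(\F\).
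It is the union of the closed subsets cut out by the ideals
\[\mathcal I_H=\ker(\pi_0\OO_{\X_G}\to\pi_0\OO_{\X_H}),\qquad H\in\F.\]

\begin{introthm}[Theorems~\ref{thm:completion} and~\ref{thm:pro}]\label{B}
Let \(G\) be a compact Lie group and \(\F\) any family of subgroups.
The recollement of \(\C_G\) defined by \(\widetilde{E\F}\) is the one defined by \(Z(\F)\subset\X_G\).
In particular, every \(R_G\)-module \(M\) satisfies
\[M^\wedge_{Z(\F)}\simeq F(E\F_+,M)\qquad\text{and}\qquad \Gamma_{Z(\F)}M\simeq E\F_+\wedge M.\]
For a finite \(G\)-CW complex \(X\) there is moreover an isomorphism of pro-coherent sheaves
\[\{\Ell^q_G(X)/\mathcal J\Ell^q_G(X)\}_{\mathcal J}\xrightarrow{\ \sim\ }\{\Ell^q_G(X\times Y)\}_{Y},\]
where \(\mathcal J\) runs over the finite products of ideals \(\mathcal I_H\) with \(H\in\F\), and \(Y\) over the finite subcomplexes of \(E\F\).
\end{introthm}

For the trivial family this says that \(R^*(X_{hG})\) is the completion of \(\Ell^*_G(X)\) along the trivial bundle.
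The closest earlier results are Tokic's theorem for finite groups and the completion theorem of Konovalov and Prikhodko for an inclusion of abelian compact Lie groups \cite[thm.~B]{KP26}.
The pro-isomorphism is the strong form in which the theorem of \cite{AHJM88} is stated.
It was left open in \cite{Tok26} even for finite groups, and our argument supplies it in that setting too (remark~\ref{rmk:tempered}).

\begin{introthm}[Theorem~\ref{thm:strat}]\label{C}
Assume that \(\pi_0R\) is regular, and let \(G\) be a compact Lie group.
Then the localizing tensor ideals of \(\C_G\) are in bijection with the subsets of \(|\X_G|\), the Balmer spectrum of \(\C_G^\omega\) is \(|\X_G|\), and every smashing ideal of \(\C_G\) is generated by compact objects.
\end{introthm}

The same holds for the universal theory.
Let \(E^{\mathrm{univ}}\) be the universal elliptic curve over the moduli stack of elliptic curves, and consider the topological space
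\[X_G=\colim_{G/A\in\Orb_\ab(G)}|\Hom(\widehat A,E^{\mathrm{univ}})|.\]

\begin{introthm}[Theorem~\ref{thm:tmf}]\label{D}
For every compact Lie group \(G\), the Balmer spectrum of the compact \(\TMF_G\)-modules is \(X_G\), and the localizing tensor ideals of \(\Mod_{\TMF_G}(\Sp_G)\) are in bijection with the subsets of \(X_G\).
For every family \(\F\), the recollement defined by \(\widetilde{E\F}\) is the one defined by the set of points with support in \(\F\).
\end{introthm}

For trivial \(G\), the description of the spectrum is Mathew's thick subcategory theorem \cite{Mat15}.
For finite groups, Barthel, Castellana, Heard, Naumann, and Pol \cite{BCHNP} proved stratification theorems for \(K\)-theory and Borel-equivariant Lubin--Tate theory, and we follow them in reducing to geometric fixed points.
The prototype for all such descriptions is Quillen's \cite{Qui71}.

\subsection{Proof ideas}

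The first task is to find functions on \(\X_G\), when the coefficient ring may contain almost none.
Let \(V\) be a representation of dimension \(n\).
On an elliptic curve, any \(n\) points impose independent conditions on the \((n+1)\)-dimensional space of sections of \(\OO((n+1)e)\), and so determine a section up to scale.
We lift this fact to \(G\)-spectra, using a Thom spectrum over \(\pp(V)\).
The result is an invertible \(R_G\)-module generated by finitely many sections.

This module is used twice.
If \(V\) is irreducible and \(n\geq2\), its geometric fixed points are both invertible and projective of rank \(n+1\), so the geometric fixed points of \(R_G\) vanish.
This makes the limit over abelian subgroups effectively finite.
If \(V\) is faithful, the module is ample, and inverting its sections gives the affine charts of \(\X_G\).

To find the points we use idempotents.
After strict henselization, the points in a fibre of a finite morphism are recorded by idempotents, and idempotents commute with limits of \(\einfty\)-rings.
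A similar use of henselization occurs in the theory of quotients by finite equivalence relations \cite{Kol12}.
With the points known, theorem~\ref{B} is a computation of geometric fixed points.

For theorem~\ref{C} the difficulty is that \(E_A\) can be singular over a regular base.
We compare it with the smooth scheme \(E_T\), for a torus \(T\supset A\), and use that \(T/A\) is connected.

\subsection{Outline}

Section~\ref{sec:prereq} states what we take from the literature.
Section~\ref{sec:scheme} constructs \(\X_G\) and develops the theory of support.
Section~\ref{sec:completion} proves theorem~\ref{B}, and section~\ref{sec:strat} proves theorems~\ref{C} and~\ref{D}.

\subsection{Conventions}

All categories are \(\infty\)-categories, subgroups are closed, and families are closed under subgroups and conjugation.
We write \(\Ab\) for the family of abelian subgroups and \(\Orb_\ab(G)\) for the category of orbits with abelian isotropy.
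We put \(R_0=\pi_0R\).
Points of a spectral scheme are those of its underlying scheme, and \(\OO(W)\) is the classical ring of functions on \(W\).
For an open subset \(W\), the symbol \(\OO_W\) also denotes the pushforward of its structure sheaf, an idempotent algebra.
We write \(D\) for duality, \(F(-,-)\) for function spectra, \(\Loc\) for the localizing subcategory generated by some objects, and \(\Loc^\otimes\) for the localizing tensor ideal.

\section{Prerequisites about equivariant elliptic cohomology}\label{sec:prereq}

\subsection{The global ring}

For abelian \(A\), the spectral scheme \(E_A\) is flat and projective over \(R\), with underlying scheme the classical \(\Hom(\widehat A,E)\).
An inclusion of groups induces a closed immersion of underlying schemes.
Let \(L\) be the standard representation of \(U(1)\), and \(e\subset E\) the zero section.

\begin{theorem}[{\cite{GM23,GLP24}; see \cite[thm.~A]{LMN26} for this formulation}]\label{thm:input}
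For tori \(T\) there are colimit preserving symmetric monoidal functors \(F_T:\Sp_T\to\QCoh(E_T)\), natural in \(T\), with \(F_T(D(T/A)_+)\simeq\OO_{E_A}\) as algebras.
The functor \(F_{U(1)}\) sends \(S^0\to S^L\) to \(\OO\to\OO(e)\).
There is a commutative algebra in global spectra for the family of abelian groups whose component \(R_T\) is, naturally in \(T\), the image of \(\OO\) under the right adjoint of \(F_T\).
The construction is also defined over the moduli stack of oriented elliptic curves, and is compatible with change of base.
\end{theorem}

We extend this global ring to all compact Lie groups by right induction \cite[§~4.5]{Sch18}.
This is the stable form of the Kan extension in \cite{GM23}, and it is the convention of \cite{Tok26}.
We need two formal properties of the resulting algebras \(R_G\); see \cite{LNP25} for the first and \cite[§~4.5]{Sch18} for the second.

First, each homomorphism \(\alpha:H\to G\) gives a colimit preserving symmetric monoidal functor \(\alpha^*:\C_G\to\C_H\), compatibly with composition and conjugation, and \(\alpha^*(R_G\wedge Y)\simeq R_H\wedge\alpha^*Y\).
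In particular \(\C_G\) is \(R\)-linear.
For an inclusion, \(\alpha^*\) is the restriction \(\Res\).
Its adjoints \(\Ind\) and \(\Coind\) satisfy the projection formula, and both preserve compact objects by the Wirthm\"uller isomorphism.

Second, \(R_G\) is \(\Ab\)-complete, that is, \(R_G\simeq F(E\Ab_+,R_G)\).
Hence so is every compact \(R_G\)-module, and a compact module vanishes if its restrictions to all abelian subgroups do.

\subsection{Abelian groups}

For tori the next lemma is known; see \cite[§~0.2]{LMN26} and compare \cite[thm.~C]{KP26}.

\begin{lemma}\label{lem:theta}
For abelian \(A\) there is a fully faithful, colimit preserving, symmetric monoidal functor \(\theta_A:\QCoh(E_A)\to\C_A\).
It is an equivalence if \(A\) is a torus.
For \(\alpha:A'\to A\) we have \(\alpha^*\theta_A\simeq\theta_{A'}\alpha^*\).
\end{lemma}
\begin{proof}
The structure sheaf of \(E_T\) is compact, so the right adjoint of \(F_T\) preserves colimits and sends \(F_TY\) to \(R_T\wedge Y\).
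Thus the induced functor \(\C_T\to\QCoh(E_T)\) is fully faithful.
Write \(T=U(1)^n\), with standard representation \(V\).
The image contains the powers of the ample line bundle \(F_TS^V\), which generate \(\QCoh(E_T)\).
So the functor is an equivalence, and we let \(\theta_T\) be its inverse.

In general, embed \(A\) in a torus \(T\) and put \(B=R_T\wedge D(T/A)_+=\Coind R_A\).
Then \(\QCoh(E_A)\simeq\Mod_B(\C_T)\).
Let \(\theta_A\) be restriction followed by extension of scalars along \(\Res B\to R_A\).
It is fully faithful on the compact generators \(B\otimes M\), since \((\Res M)^A\simeq(B\otimes M)^T\) for every \(M\).
It preserves their compactness, so it is fully faithful.

Given embeddings of \(A'\) and \(A\) in tori, \(\alpha\) extends to a homomorphism of these tori.
The last claim then follows from the naturality of \(F_T\).
Taking \(\alpha\) to be the identity shows that the embedding does not matter.
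\end{proof}

For an open \(W\subset E_A\), the idempotent algebra \(\theta_A(\OO_W)\) therefore has fixed points \(\Gamma(W,\OO)\), and \(\alpha^*\) acts on these by pulling back functions.
Equivalences between idempotent algebras are unique, so no choices enter this identification.

\begin{definition}
Let \(x\) be a point of \(E_A\), and \(\bar x:\widehat A\to E(k)\) a geometric point over it.
Its \emph{support} \(\supp(x)\) is the subgroup of \(A\) with character group \(\widehat A/\ker\bar x\).
We write \(\Inj_A\subset|E_A|\) for the set of points with support \(A\).
\end{definition}

Equivalently, \(\supp(x)\) is the smallest subgroup \(B\) with \(x\in E_B\).

\begin{lemma}\label{lem:phi}
Let \(\mathcal P\) be the family of proper subgroups of \(A\). Then
\[R_A\wedge\widetilde{E\mathcal P}\simeq\theta_A\Big(\bigotimes_{0\neq\chi\in\widehat A}\OO_{\{x\mid x(\chi)\neq0\}}\Big).\]
In particular, if the stalks of \(\mathcal N\in\QCoh(E_A)\) vanish on \(\Inj_A\), then \(\Phi^A\theta_A(\mathcal N)=0\).
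\end{lemma}
\begin{proof}
Every proper subgroup lies in the kernel of a nontrivial character, so \(\widetilde{E\mathcal P}\) is the smash product of the \(S^{\infty\chi}\) for \(\chi\ne0\).
Also \(R_A\wedge S^{\infty\chi}\simeq\theta_A(\chi^*\OO_{E\setminus e})\).
Locally on \(E_A\), the displayed sheaf is obtained by inverting a set of functions, and the primes of this localization are the points of \(\Inj_A\).
\end{proof}

\subsection{Recollements associated to subsets of schemes}

Let \(\X\) be a nonconnective spectral scheme with noetherian underlying scheme.
A subset \(Z\) that is closed under specialization determines a cofibre sequence
\[\Gamma_Z\to\OO\to L_Z,\qquad L_Z=\colim_{Z'\subset Z\text{ closed}}\OO_{\X\setminus Z'},\]
with \(L_Z\) an idempotent algebra.
The stalks of \(\Gamma_Z\) vanish outside \(Z\).
If \(\X\) is affine and \(Z=V(f_1,\dots,f_s)\), then
\begin{equation}\label{eq:koszul}
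\Gamma_Z=\colim_lK_l(f),\qquad K_l(f)=\bigotimes_{a=1}^s\fib(f_a^l:\OO\to\OO).
\end{equation}

For a point \(x\), let \(\Gamma_x\) be the local cohomology of the stalk \(\OO_x\) at its maximal ideal.
We have \(\Gamma_x\otimes\Gamma_x\simeq\Gamma_x\), and \(\Gamma_x\otimes\Gamma_y=0\) for \(x\neq y\); see \cite{BIK11}.
If \(x\) is a generic point of a closed subset \(Z\), there is a cofibre sequence \(\Gamma_{Z\setminus\{x\}}\to\Gamma_Z\to\Gamma_x\).
Noetherian induction then gives
\begin{equation}\label{eq:ltg}
\OO\in\Loc(\Gamma_x\mid x\in\X).
\end{equation}

Given a colimit preserving symmetric monoidal functor \(\QCoh(\X)\to\C\), we use the same symbols for the images of these objects.
The idempotent algebra \(L_Z\) defines a recollement of \(\C\), with \(\Gamma_ZM=\Gamma_Z\otimes M\) and \(M^\wedge_Z=\underline{\mathrm{map}}(\Gamma_Z,M)\).
In the situation of \eqref{eq:koszul}, the latter is the usual completion at the ideal \((f_1,\dots,f_s)\).

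\section{The scheme of a compact Lie group}\label{sec:scheme}

\subsection{An ample line bundle}\label{ssec:line}

Let \(V=\cc^n=L_1\oplus\dots\oplus L_n\) with \(n\geq1\).
Let \(U=U(n)\), let \(T\) be its diagonal torus, with characters \(\chi_1,\dots,\chi_n\), and put \(m=n+1\).
Thus \(E_T=E^n\), with projections \(p_j\) and partial diagonals \(\Delta_{ij}\).

\begin{construction}\label{cons:K}
Let \(P=(R_{U(1)}\wedge S^{mL})^{U(1)}\simeq\Gamma(E,\OO(me))\).
By Riemann--Roch this is a projective \(R\)-module of rank \(m\), and \(P_0=\pi_0P\) is the classical module of sections.
There is a tautological map \(P\otimes_RR_{U(1)}\to R_{U(1)}\wedge S^{mL}\).

Let \(U'=U(1)\times U(n-1)\) be the stabilizer of \(L_1\), and \(\lambda:U'\to U(1)\) the projection.
Apply \(\lambda^*\) to the tautological map and take the adjoint.
This gives
\[\mathrm{ev}:P\otimes_RR_U\longrightarrow N:=\Coind_{U'}^U(R_{U'}\wedge S^{m\lambda})\simeq R_U\wedge D\big(\pp(V)^{-m\gamma}\big),\]
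where \(\gamma\) is the tautological line bundle on \(\pp(V)=U/U'\).
Let \(K\in\C_U\) be the fibre of \(\mathrm{ev}\). It is compact.
\end{construction}

\begin{lemma}\label{lem:K}
The restriction of \(K\) to \(T\) corresponds to a line bundle on \(E^n\), and \(\pi_0\) identifies it with a subbundle of \(P_0\otimes\OO\).
The resulting morphism from \(E^n\) to the projective space \(|me|\) of lines in \(P_0\) is finite.
\end{lemma}
\begin{proof}
Put \(V_j=L_1\oplus\dots\oplus L_j\), and filter \(\pp(V)\) by the \(T\)-spaces \(\pp(V_j)\).
The \(j\)-th filtration quotient of the Thom spectrum is \(S^{\Hom(L_j,V_{j-1})}\wedge S^{-mL_j}\).
So the sheaf corresponding to \(\Res N\) has a finite filtration whose quotients are the even line bundles
\[\mathcal N_j=p_j^*\OO(me)\otimes\OO\Big(-\sum_{i<j}\Delta_{ij}\Big).\]
It is therefore even, and its \(\pi_0\) is a vector bundle \(\mathcal N\) of rank \(n\).

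Restriction to the fixed points \(L_1,\dots,L_n\) gives a filtered map
\[\rho:\mathcal N\to\mathcal B=\bigoplus_jp_j^*\OO(me).\]
On filtration quotients it is given by Euler classes, that is, by the inclusions \(\mathcal N_j\subset p_j^*\OO(me)\).
So \(\rho\) is injective, and its determinant has divisor \(\sum_{i<j}\Delta_{ij}\).
The \(j\)-th component of \(\rho\circ\mathrm{ev}\) is the pullback of the tautological map along \(\chi_j\).
Hence \(\rho\circ\mathrm{ev}\) sends a section \(f\) to \((p_j^*f)_j\).

Now work on the underlying schemes.
Let \(\mathcal D\subset E^n\times E\) be the sum of the graphs of the \(p_j\), and let \(\mathrm{pr}\) be the projection to \(E^n\).
Filtering by the partial sums of \(\mathcal D\) shows that \(\mathcal Q=\mathrm{pr}_*(\OO(me)|_{\mathcal D})\) also has a filtration with quotients \(\mathcal N_j\).
Thus \(\mathcal Q\) also embeds in \(\mathcal B\), with the same determinant divisor.

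The line bundle \(\OO(me-\mathcal D)\) has degree one on each fibre.
So \(P_0\otimes\OO\to\mathcal Q\) is surjective, with kernel the line bundle \(\mathrm{pr}_*\OO(me-\mathcal D)\).
It follows that the image of \(\rho\circ\mathrm{ev}\) is \(\mathcal Q\), whence \(\mathcal Q\subset\mathcal N\) inside \(\mathcal B\).
The determinants agree, so \(\mathcal Q=\mathcal N\).
This proves the first claim.

The morphism to \(|me|\) sends \((z_1,\dots,z_n)\) to the divisor \([z_1]+\dots+[z_n]+[-\sum z_j]\).
It is proper with finite fibres, hence finite.
\end{proof}

\begin{proposition}\label{prop:invertible}
The module \(K\) is invertible in \(\C_U\).
\end{proposition}
\begin{proof}
The cofibre of \(DK\otimes K\to R_U\) is compact, and vanishes on \(T\) by lemma~\ref{lem:K}.
Every abelian subgroup of \(U\) is conjugate into \(T\), so the cofibre vanishes.
\end{proof}

For finite groups, the following proposition is \cite[prop.~5.4.4]{BDL26}.

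\begin{proposition}\label{prop:vanish}
If \(H\) is a nonabelian compact Lie group, then \(\Phi^HR_H=0\).
\end{proposition}
\begin{proof}
Choose an irreducible representation \(\alpha:H\to U(n)\) with \(n\geq2\), and put \(Q=\Phi^HR_H\).
The action of \(H\) on \(\pp(V)\) has no fixed points, so \(\Phi^H\alpha^*N=0\).
Hence \(P\otimes_RQ\simeq\Phi^H\alpha^*K\) is an invertible \(Q\)-module.
It is also projective of rank \(m\).
So \(\pi_0\) of its endomorphism ring is a projective \(\pi_0Q\)-module of rank both \(1\) and \(m^2>1\), which forces \(\pi_0Q=0\).
\end{proof}

\begin{corollary}\label{cor:nilpotent}
For every compact Lie group \(G\) the following hold.
\begin{enumerate}
\item Every \(R_G\)-module is \(\Ab\)-complete.
\item The functors \(\Phi^A\), for \(A\subset G\) abelian, are jointly conservative on \(\C_G\). So are the restrictions to abelian subgroups.
\item The unit lies in the thick subcategory generated by the \(R_G\wedge D(G/A)_+\) with \(A\) abelian.
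\end{enumerate}
\end{corollary}
\begin{proof}
Geometric fixed points are jointly conservative on \(\Sp_G\), so \(R_G\wedge\widetilde{E\Ab}=0\).
This gives (1) and (2).
The compact object \(R_G\simeq R_G\wedge E\Ab_+\) is a retract of \(R_G\wedge Y_+\) for a finite subcomplex \(Y\subset E\Ab\).
Dualizing gives (3).
\end{proof}

In the language of \cite{MNN17}, \(R_G\) is \(\Ab\)-nilpotent.

\subsection{Charts and finiteness}

Fix an embedding \(G\subset U=U(n)\).

\begin{construction}\label{cons:charts}
Put \(\LL=K^{-1}\), and choose generators of the \(R_0\)-module dual to \(P_0\).
Dualizing \(K\to P\otimes_RR_U\) turns them into sections \(x_0,\dots,x_r:R_U\to\LL\).
By lemma~\ref{lem:K}, their restrictions to \(T\) define a finite morphism \(E^n\to\pp^r_{R_0}\).
Let \(W_i\subset E^n\) be the affine open subset on which \(x_i\) is invertible, and put
\[S_i=\colim\big(R_U\xrightarrow{x_i}\LL\xrightarrow{x_i}\LL^{2}\to\cdots\big).\]
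The restriction of \(S_i\) to \(T\) is \(\theta_T(\OO_{W_i})\).

Restriction to \(T\) is conservative by corollary~\ref{cor:nilpotent}, so the following facts can be checked on \(E^n\).
The module \(S_i\) is an idempotent algebra, over which \(x_i\) trivializes \(\LL\).
The elements \(t_{ij}=x_j/x_i\in\pi_0^US_i\) satisfy \(S_i[t_{ij}^{-1}]\simeq S_i\otimes S_j\).
Finally \(R_U\simeq\lim_IS_I\), where \(S_I=\bigotimes_{i\in I}S_i\) and \(I\) runs over the nonempty subsets of \(\{0,\dots,r\}\).

We use the same names for the restrictions of these algebras to subgroups.
Let \(\Lambda_i\) be the polynomial ring over \(R_0\) on the \(t_{ij}\) with \(j\neq i\).
It maps to \(\pi_0^HS_i\) for every \(H\subset U\).
\end{construction}

\begin{proposition}\label{prop:finite}
For compact \(M\in\C_G\), each \(\pi_q^G(M\otimes S_i)\) is a finitely generated \(\Lambda_i\)-module.
\end{proposition}
\begin{proof}
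Replacing \(M\) by \(\Coind_G^UM\), we may assume that \(G=U\).
Since \(\Lambda_i\) is noetherian, the modules satisfying the conclusion for all \(q\) form a thick subcategory.
By corollary~\ref{cor:nilpotent}(3) it is enough to treat \(M\wedge D(U/A)_+\) for \(A\subset T\).
The group in question is then \(\pi_q^T(M\wedge D(T/A)_+\otimes S_i)\).
This is a homotopy group of the sections over \(W_i\) of a perfect complex on \(E^n\).
It is finitely generated over \(\OO(W_i)\), which is finite over \(\Lambda_i\).
\end{proof}

\begin{construction}\label{cons:X}
Fixed points commute with inverting elements, so \((S_i\otimes S_j)^G\simeq S_i^G[t_{ij}^{-1}]\).
The affine spectral schemes \(\Spec S_i^G\) therefore glue to a nonconnective spectral scheme \(\X_G\).
By proposition~\ref{prop:finite}, the \(t_{ij}\) define a finite morphism from its underlying scheme to \(\pp^r_{R_0}\).

The unit of \(\Mod_{S_I}(\C_G)\) is compact, so the canonical symmetric monoidal functor \(\Mod(S_I^G)\to\Mod_{S_I}(\C_G)\) is fully faithful.
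Taking the limit over \(I\) gives
\[\theta_G:\QCoh(\X_G)\to\C_G.\]
Its right adjoint \(\EE\) is given on the charts by \(M\mapsto(M\otimes S_i)^G\).
Thus \(\theta_G\) is fully faithful, and the global sections of \(\EE(M)\) are \(M^G\).
For \(W\subset\X_G\) open we put \(R_G[W]=\theta_G(\OO_W)\).
\end{construction}

Let \(A\subset G\) be abelian.
Conjugating \(A\) into \(T\) shows that \(\Res_AS_i\simeq\theta_A(\OO_{W_{i,A}})\) for an affine open subset \(W_{i,A}\subset E_A\).
The restriction maps \(\pi_0^GS_i\to\pi_0^AS_i=\OO(W_{i,A})\) glue to a finite morphism of underlying schemes
\[c_A:E_A\to\X_G.\]
By lemma~\ref{lem:theta} it is natural in \(G/A\in\Orb_\ab(G)\).
We have
\begin{equation}\label{eq:res}
\Res_AR_G[W]\simeq\theta_A(\OO_{c_A^{-1}W}).
\end{equation}
Indeed, this is clear for a principal open subset of a chart, and follows in general by Mayer--Vietoris.

\subsection{Theory of support}

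\begin{proposition}\label{prop:points}
For every algebraically closed field \(k\), the morphisms \(c_A\) induce a bijection and a homeomorphism
\[\colim_{G/A\in\Orb_\ab(G)}E_A(k)\xrightarrow{\ \sim\ }\X_G(k),\qquad \colim_{G/A\in\Orb_\ab(G)}|E_A|\xrightarrow{\ \sim\ }|\X_G|.\]
\end{proposition}
\begin{proof}
We prove the first claim fibrewise over \(\pp^r(k)\).
Fix a chart, write \(S=S_i\) and \(\Lambda=\Lambda_i\), and fix a homomorphism \(t:\Lambda\to k\).
Let \(\Lambda'\) be the strict henselization of \(\Lambda\) at \(t\).
A finite \(\Lambda'\)-algebra is a product of local rings, each of which has exactly one \(\Lambda'\)-algebra map to \(k\).
So for every finite \(\Lambda\)-algebra \(C\) there is a natural bijection
\begin{equation}\label{eq:idem}
\Idem(C\otimes_\Lambda\Lambda')\cong\{0,1\}^{\Hom_\Lambda(C,k)},
\end{equation}
where \(\Idem\) denotes the set of idempotents.

The ring \(\pi_0^GS\otimes_\Lambda\Lambda'\) is a filtered colimit of \'etale \(\pi_0^GS\)-algebras.
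By \cite[thm.~7.5.0.6]{HA} it lifts to a flat \(\einfty\)-algebra over \(S^G\).
Extending scalars to this algebra gives a commutative algebra \(S'\) in \(\C_G\) with \(\pi_*^HS'=\pi_*^HS\otimes_\Lambda\Lambda'\) for all \(H\subset G\).
By corollary~\ref{cor:nilpotent}(1), there is an equivalence of \(\einfty\)-rings
\[(S')^G\simeq\lim_{G/A\in\Orb_\ab(G)^{\mathrm{op}}}(S')^A.\]

The functor \(\Idem\circ\pi_0\) on \(\einfty\)-rings is corepresented by the \'etale algebra \(\mathbb S\times\mathbb S\), so it preserves limits.
By proposition~\ref{prop:finite} and \eqref{eq:idem}, the map
\[\colim_{G/A}\Hom_\Lambda(\pi_0^AS,k)\to\Hom_\Lambda(\pi_0^GS,k)\]
therefore induces a bijection on functions to \(\{0,1\}\).
So it is a bijection.

The second map is continuous, and it is surjective by the first claim.
If points of \(E_A\) and \(E_{A'}\) have the same image, then they lift to a geometric point of \(E_A\times_{\X_G}E_{A'}\), so the first claim also gives injectivity.

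Finally, \(G\) has finitely many orbit types on the compact manifold \(U/T\).
Let \(A_1,\dots,A_s\) represent the isotropy groups.
They are abelian, and every abelian subgroup of \(G\) is subconjugate to one of them.
Thus \(\coprod_jE_{A_j}\to\X_G\) is finite and surjective, hence a quotient map of spaces.
\end{proof}

The support of a point of \(E_A\) does not change when \(A\) is enlarged, and it is conjugated when \(A\) is conjugated.
Every point comes from exactly one point of the scheme of its support.
So the two colimits above can be computed at once.

\begin{corollary}\label{cor:support}
We have \(|\X_G|=\coprod_{(A)}\Inj_A/N_G(A)\) as sets, and likewise for \(k\)-points.
In particular, each \(x\in\X_G\) has a well-defined conjugacy class of abelian subgroups \(\supp(x)\), and \(\supp(c_A(y))\) is the class of \(\supp(y)\).
\end{corollary}

\begin{theorem}\label{thm:scheme}
Theorem~\ref{A} holds.
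Moreover, \(R_G[W]\) is the unique idempotent algebra satisfying \eqref{eq:res} for all abelian \(A\subset G\), and the structure sheaf of \(\X_G\) is \(W\mapsto R_G[W]^G\).
\end{theorem}
\begin{proof}
If two idempotent algebras satisfy \eqref{eq:res}, then both map to their tensor product by equivalences, by corollary~\ref{cor:nilpotent}(2).
The structure sheaf is as stated because \(\theta_G\) is fully faithful.
Together with proposition~\ref{prop:points}, this describes \(\X_G\) and \(\theta_G\) without reference to the embedding \(G\subset U\).
For abelian \(G\) the description gives \(E_G\).

Projectivity and coherence follow from construction~\ref{cons:X} and proposition~\ref{prop:finite}.
The description of the points is corollary~\ref{cor:support}.

A homomorphism \(\alpha:H\to G\) takes abelian subgroups to abelian subgroups, and so induces a continuous map \(|\X_H|\to|\X_G|\).
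Uniqueness gives \(\alpha^*R_G[W]\simeq R_H[\alpha^{-1}W]\), hence a map of structure sheaves.
The map is local, since \(R_G[W][g^{-1}]\) is the algebra of the nonvanishing locus of a function \(g\), and \(\alpha^*\) commutes with inverting \(g\).
If \(\alpha\) is injective we may use the same \(U\) for both groups.
Then both schemes are finite over \(\pp^r_{R_0}\), so the morphism is finite.
\end{proof}

\begin{remark}
If \(\Inj_A\) is nonempty, then the torsion of \(\widehat A\) embeds in \(E(k)\) for some \(k\), so \(A\) is topologically generated by two elements.
By lemma~\ref{lem:phi}, only such subgroups can have nonzero geometric fixed points.
This gives a proof of the descent statement of Gepner and Meier mentioned in the introduction.
\end{remark}

\section{Family completion}\label{sec:completion}

\subsection{The equivalence of recollements}

Let \(\F\) be a family of subgroups of \(G\).
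For \(H\subset G\), the image of the finite morphism \(\X_H\to\X_G\) is \(V(\mathcal I_H)\).
By corollary~\ref{cor:support} it consists of the points whose support is subconjugate to \(H\).
Hence
\[Z(\F):=\{x\in\X_G\mid\supp(x)\subset\F\}=\bigcup_{H\in\F}V(\mathcal I_H)\]
is closed under specialization.
It need not be closed when \(G\) has positive dimension.

\begin{theorem}\label{thm:completion}
There is an equivalence of idempotent algebras \(R_G\wedge\widetilde{E\F}\simeq L_{Z(\F)}\) in \(\C_G\).
Hence the two associated recollements agree.
\end{theorem}
\begin{proof}
Put \(Z=Z(\F)\), and let \(A\subset G\) be abelian.
By \eqref{eq:res}, the restrictions of \(L_Z\) and \(\Gamma_Z\) to \(A\) are the images under \(\theta_A\) of \(L_{c_A^{-1}Z}\) and \(\Gamma_{c_A^{-1}Z}\).

If \(A\in\F\), then \(c_A^{-1}Z=E_A\), so \(\Phi^AL_Z=0\).
If \(A\notin\F\), then \(c_A^{-1}Z\) misses \(\Inj_A\) by corollary~\ref{cor:support}.
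Then \(\Phi^A\Gamma_Z=0\) by lemma~\ref{lem:phi}, so that \(\Phi^AR_G\simeq\Phi^AL_Z\).
In either case both maps in
\[R_G\wedge\widetilde{E\F}\longrightarrow L_Z\wedge\widetilde{E\F}\longleftarrow L_Z\]
become equivalences under \(\Phi^A\).
Now apply corollary~\ref{cor:nilpotent}(2).
\end{proof}

\subsection{The pro-isomorphism}

Let \(\mathcal J\) run over the finite products of the ideals \(\mathcal I_H\) with \(H\in\F\).
A closed subset of \(Z(\F)\) has finitely many generic points.
So these ideals are cofinal among all coherent ideals with vanishing locus in \(Z(\F)\), and the same is true on each chart.

Let \(X\) be a finite \(G\)-CW complex.
The sheaf \(\Ell^q_G(X\times G/H)\) is a module over \(\pi_0\OO_{\X_H}\), so it is killed by \(\mathcal I_H\).
By induction over cells, \(\Ell^q_G(X\times Y)\) is killed by some \(\mathcal J\) for each finite subcomplex \(Y\subset E\F\).
The projections \(X\times Y\to X\) thus define a map of pro-objects.

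\begin{theorem}\label{thm:pro}
The map \(\{\Ell^q_G(X)/\mathcal J\Ell^q_G(X)\}_{\mathcal J}\to\{\Ell^q_G(X\times Y)\}_Y\) is an isomorphism of pro-objects.
\end{theorem}
\begin{proof}
We may check this on each of the finitely many charts, so we work in \(\Mod_S(\C_G)\) with \(S=S_i\).
Put \(M=S\wedge DX_+\).
For a compact \(S\)-module \(Q\) write \(h(Q)=\pi_{-q}^G(M\otimes DQ)\), and abbreviate \(h(S\wedge Y_+)\) to \(h(Y)\).
We must show the following, where \(J\) denotes an ideal of \(\pi_0^GS\) with \(V(J)\subset Z(\F)\).
\begin{enumerate}
\item For every \(J\) there is a \(Y\) with \(\ker(h(S)\to h(Y))\subset Jh(S)\).
\item For every \(Y\) there is a \(Y'\supset Y\) such that the image of \(h(Y')\to h(Y)\) lies in the image of \(h(S)\).
\end{enumerate}

Let \(f=(f_1,\dots,f_s)\) generate \(J\), and consider the compact objects \(K_l(f)\to S\) of \eqref{eq:koszul}.
The homotopy groups of \(M^G\) are finitely generated over a noetherian ring, so their higher Koszul homology with respect to \((f_1^l,\dots,f_s^l)\) is pro-zero in \(l\).
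The Koszul spectral sequence has finitely many columns, and therefore gives a pro-isomorphism
\begin{equation}\label{eq:AR}
\{h(S)/(f_1^l,\dots,f_s^l)h(S)\}_l\xrightarrow{\ \sim\ }\{h(K_l(f))\}_l.
\end{equation}

By theorem~\ref{thm:completion}, we have
\[\colim_YS\wedge Y_+\simeq\colim_J\Gamma_{V(J)}S\]
over \(S\).
By compactness, each \(K_l(f)\to S\) factors through some \(S\wedge Y_+\), and each \(S\wedge Y_+\to S\) factors through some \(K_l(f)\).

For (1), use \eqref{eq:AR} to choose \(l\) with \(\ker(h(S)\to h(K_l(f)))\subset Jh(S)\).
Then choose \(Y\) such that \(K_l(f)\to S\) factors through \(S\wedge Y_+\).

For (2), choose a map \(S\wedge Y_+\to K_l(f)\) over \(S\).
By \eqref{eq:AR} there is an \(l'\geq l\) such that the image of \(h(K_{l'}(f))\to h(K_l(f))\) lies in the image of \(h(S)\).
Choose a map \(K_{l'}(f)\to S\wedge Y'_+\) over \(S\), with \(Y'\supset Y\).
The composite
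\[S\wedge Y_+\to K_l(f)\to K_{l'}(f)\to S\wedge Y'_+\]
and the inclusion agree after mapping to \(S\).
Their source is killed by \(\widetilde{E\F}\), so they already agree after mapping to \(S\wedge E\F_+\).
By compactness they agree after enlarging \(Y'\), and (2) follows.
\end{proof}

\begin{corollary}
Let \(\mathcal I\) be the ideal of the section \(\Spec R_0\to\X_G\) defined by the trivial subgroup.
For every finite \(G\)-CW complex \(X\) we have
\[R^q(X_{hG})\cong\lim_lH^0\big(\X_G,\Ell^q_G(X)/\mathcal I^l\Ell^q_G(X)\big).\]
\end{corollary}
\begin{proof}
For finite \(Y\subset EG\), the sheaves \(\Ell^*_G(X\times Y)\) live on a thickening of the affine scheme \(\Spec R_0\), and so have no higher cohomology.
Hence \(R_G^q(X\times Y)=H^0(\X_G,\Ell^q_G(X\times Y))\).
By theorem~\ref{thm:pro} these groups are pro-isomorphic to the tower in the statement, whose transition maps are surjective.
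The Milnor sequence identifies their limit with \(R_G^q(X\times EG)=R^q(X_{hG})\).
\end{proof}

\begin{remark}\label{rmk:tempered}
The proof of theorem~\ref{thm:pro} uses only the equality of the two recollements and finite generation over a noetherian ring.
For the tempered cohomology of a finite group over a noetherian base, these are \cite[thm.~A]{Tok26} and the finiteness results of \cite[§~4.7]{Ell3}.
So the pro-isomorphism holds there as well, at all heights.
\end{remark}

\section{Stratification}\label{sec:strat}

\subsection{Stratification over regular affines}

In this subsection \(R_0\) is regular.
For \(M\in\C_G\) put
\[\Supp(M)=\{x\in\X_G\mid\Gamma_x\otimes M\neq0\}.\]
We use the following theorem of Dell'Ambrogio and Stanley \cite[thm.~1.3]{DS16}.
If \(B\) is an even, weakly periodic \(\einfty\)-ring with \(\pi_0B\) regular noetherian, and \(y\in\Spec\pi_0B\), then every nonzero object of \(\Gamma_y\otimes\Mod(B)\) generates it as a localizing subcategory.

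\begin{lemma}\label{lem:minab}
Let \(A\) be abelian and \(y\in\Inj_A\).
Then every nonzero object of \(\Gamma_y\otimes\C_A\) generates it as a localizing subcategory.
\end{lemma}
\begin{proof}
Embed \(A\) in a torus \(T\), and choose an affine open \(W\subset E_T\) containing \(y\).
Put \(B=\Gamma(W,\OO_{E_T})\) and \(C=\Gamma(W,\OO_{E_A})\).
The ring \(\pi_0B\) is smooth over \(R_0\), hence regular, and it surjects onto \(\pi_0C\).

By lemma~\ref{lem:phi}, \(\Gamma_y\) is a module over \(R_A\wedge\widetilde{E\mathcal P}\).
The category of such modules is generated by its unit, because \(\widetilde{E\mathcal P}\) kills the other orbits.
So \(\Gamma_y\otimes\C_A=\Loc(\Gamma_y)\), and \(\theta_A\) identifies this category with \(\Gamma_y\otimes\Mod(C)\).

We claim that every \(C\)-module \(M\) satisfies
\begin{equation}\label{eq:loc}
\Loc(M)=\Loc(C\otimes_BM)\quad\text{in }\Mod(C).
\end{equation}
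The bar resolution shows that \(M\in\Loc(C\otimes_BM)\).

For the converse, note that \(\theta_T\) is monoidal, so \(C\otimes_BC\) is the ring of sections over \(W\) of the algebra \(R_T\wedge D(T/A\times T/A)_+\).
Let \(Q\) be the space \(T/A\) with trivial action.
The map \((u,v)\mapsto(u,u^{-1}v)\) is an isomorphism of \(T\)-spaces \(T/A\times T/A\cong T/A\times Q\), taking the diagonal to \(T/A\times\{1\}\).
Thus \(C\otimes_BC\) is the cochain algebra \(C^Q\), and the multiplication map is evaluation at \(1\in Q\).

A finite cell structure on \(Q\) filters \(C^Q\), as a module over itself, by shifts of \(C\) with \(C^Q\) acting through evaluation at points of \(Q\).
Since \(Q\) is connected, all these evaluations are equivalent to the one at \(1\).
So \(C\otimes_BC\) lies in the thick subcategory of bimodules generated by the diagonal bimodule \(C\).
Tensoring with \(M\) proves \eqref{eq:loc}.

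Now let \(M\) and \(M'\) be nonzero objects of \(\Gamma_y\otimes\Mod(C)\).
As \(B\)-modules they lie in \(\Gamma_y\otimes\Mod(B)\), so they generate the same localizing subcategory of \(\Mod(B)\).
Apply \(C\otimes_B-\) and \eqref{eq:loc}.
\end{proof}

\begin{proposition}\label{prop:minimal}
Let \(M\in\C_G\) and \(x\in\Supp(M)\). Then \(\Gamma_x\in\Loc^\otimes(M)\).
\end{proposition}
\begin{proof}
We may replace \(M\) by \(\Gamma_x\otimes M\neq0\).
For abelian \(A'\subset G\) the morphism \(c_{A'}\) is finite, so
\[\Res_{A'}\Gamma_x\simeq\bigoplus_{c_{A'}(y)=x}\Gamma_y.\]
If \(y\notin\Inj_{A'}\), then some nontrivial character vanishes at \(y\), and \(\Phi^{A'}\Gamma_y=0\) by lemma~\ref{lem:phi}.

Let \(A\) represent \(\supp(x)\).
By corollary~\ref{cor:support}, we conclude that \(\Phi^{A'}\Gamma_x=0\) unless \(A'\) is conjugate to \(A\).
So \(\Gamma_x\simeq\Gamma_x\wedge E\F_+\), where \(\F\) is the family generated by \(A\).
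The space \(E\F\) is the realization of the \v Cech nerve of \(G/A\), and therefore
\begin{equation}\label{eq:ind}
\Gamma_x\in\Loc^\otimes(G/A_+\wedge\Gamma_x).
\end{equation}
Tensoring with \(M\) shows that \(\Res_AM\neq0\).

A compact Lie group is not isomorphic to a proper subgroup of itself.
So by corollary~\ref{cor:support} the points \(y\in E_A\) over \(x\) all lie in \(\Inj_A\), and they form one orbit under \(N_G(A)\).
One of the summands \(\Gamma_y\otimes\Res_AM\) is nonzero.
Conjugation by \(N_G(A)\) preserves \(\Res_AM\) and permutes these summands transitively, so all are nonzero.

Lemma~\ref{lem:minab} now gives \(\Res_A\Gamma_x\in\Loc(\Res_AM)\).
Inducing to \(G\) gives \(G/A_+\wedge\Gamma_x\in\Loc^\otimes(M)\), and \eqref{eq:ind} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:strat}
The assignment \(Z\mapsto\{M\mid\Supp(M)\subset Z\}\) is a bijection from the subsets of \(|\X_G|\) to the localizing tensor ideals of \(\C_G\).
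The support induces a homeomorphism \(|\X_G|\cong\Spc(\C_G^\omega)\), and every smashing ideal is generated by compact objects.
\end{theorem}
\begin{proof}
By \eqref{eq:ltg} and proposition~\ref{prop:minimal}, we have \(\Loc^\otimes(M)=\Loc^\otimes(\Gamma_x\mid x\in\Supp(M))\).
Since \(\theta_G\) is fully faithful, \(\Supp(\Gamma_x)=\{x\}\).
This proves the first claim, and also that \(\Supp(M\otimes M')=\Supp(M)\cap\Supp(M')\).

Let \(M\) be compact, and let \(x\) correspond to a prime \(\p\) of \(\pi_0^GS_i\).
The localization \((M\otimes S_i)_\p\) vanishes exactly when \(x\) is outside the support of the coherent sheaf \(\pi_0\EE(M\otimes DM)\).
If it does not vanish, its endomorphism spectrum is nonzero and has finitely generated homotopy groups.
By Nakayama's lemma it then stays nonzero after tensoring with a Koszul object on generators of \(\p\), so \(\Gamma_x\otimes M\neq0\).
Thus \(\Supp(M)\) is the support of a coherent sheaf, and is closed.

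Conversely, an element \(g\in\pi_0^GS_i\) has the form \(f/x_i^l\) for a map \(f:R_G\to\LL^l\).
The cofibre of \(x_if\) is compact, and its support is the complement in \(\X_G\) of the principal open subset \(\{g\neq0\}\) of the chart.
Taking finite tensor products shows that every closed subset is the support of a compact object.

A compact object in the localizing subcategory generated by a set of compact objects lies in the thick subcategory they generate \cite{Nee92}.
So \(\Supp\) gives a bijection between the thick tensor ideals of \(\C_G^\omega\) and the subsets closed under specialization.
A support datum on a noetherian sober space with this property is the Balmer spectrum \cite[thm.~5.2]{Bal05}.

It follows that \(L_Z\) is the finite localization associated to \(Z\), so that \(\C_G\) is stratified in the sense of \cite{BHS23}.
In a stratified category with noetherian spectrum, all smashing ideals are compactly generated \cite[thm.~9.11]{BHS23}.
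\end{proof}

In particular the whole spectral scheme \(\X_G\) is determined by \(\C_G\): its sections over \(W\) are the endomorphisms of the unit in the finite localization associated to the complement of \(W\).

\subsection{Topological modular forms}

We use two results of Mathew and Meier \cite[thms.~7.2,~7.6]{MM15}.
Global sections give an equivalence from quasi-coherent sheaves on the moduli stack of oriented elliptic curves to \(\TMF\)-modules.
The map \(\TMF[1/N]\to\TMF(N)\) is a faithful Galois extension with group \(\mathrm{GL}_2(\zz/N)\).

For \(N\geq3\) the ring \(\TMF(N)\) is even and weakly periodic, and its \(\pi_0\) is smooth over \(\zz[1/N]\).
So all our results apply to it.
Being faithful and dualizable, it generates the perfect \(\TMF[1/N]\)-modules as a thick tensor ideal.

\begin{lemma}\label{lem:basechange}
For \(R=\TMF(N)\) with \(N\geq3\), the map \(\TMF_G\otimes_{\TMF}R\to R_G\) is an equivalence.
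\end{lemma}
\begin{proof}
For tori this follows from theorem~\ref{thm:input}, the first result above, and base change for the proper morphism from \(E^{\mathrm{univ}}_T\) to the moduli stack.
For abelian groups it follows by restriction.
So in general \(R_G\) is the \(\Ab\)-completion of the source.

The exact functor \(Q\mapsto F(E\Ab_+,\TMF_G\otimes_{\TMF}Q)\) therefore sends \(\TMF(N)\)-modules to \(\TMF(N)_G\)-modules, and it sends \(\TMF\) to \(\TMF_G\).
By Mayer--Vietoris, \(\TMF\) lies in the thick subcategory generated by the \(\TMF(3)\)-modules and the \(\TMF(4)\)-modules.
So proposition~\ref{prop:vanish} gives \(\Phi^H\TMF_G=0\) for nonabelian \(H\).
Hence every \(\TMF_G\)-module is \(\Ab\)-complete, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:tmf}
Theorem~\ref{D} holds.
\end{theorem}
\begin{proof}
Fix \(N\in\{3,4,12\}\), and put \(R=\TMF(N)\) and \(\Pi=\mathrm{GL}_2(\zz/N)\).
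Let \(\X_G\) and \(\C_G\) refer to \(R\).
Colimits commute with each other, so proposition~\ref{prop:points} identifies the open subset \(X_G[1/N]\subset X_G\) with \(|\X_G|/\Pi\).
This is a noetherian sober space.

Let \(\mathcal T=\Mod_{\TMF_G}(\Sp_G)\).
By lemma~\ref{lem:basechange}, extension of scalars is a functor \(f^*:\mathcal T[1/N]\to\C_G\).
Its right adjoint \(f_*\) preserves compact objects and satisfies the projection formula, and \(f^*f_*\simeq\bigoplus_{\sigma\in\Pi}\sigma^*\).
Moreover \(M\) and \(f_*f^*M\) generate the same thick tensor ideal.

For a localizing tensor ideal \(\mathcal K\) of \(\mathcal T[1/N]\), let \(\mathcal K'\) be the ideal generated by \(f^*\mathcal K\).
The image of \(f^*\) generates \(\C_G\), so the projection formula gives \(f_*\mathcal K'\subset\mathcal K\).
Hence \(\mathcal K=\{M\mid f^*M\in\mathcal K'\}\).
Conversely, a \(\Pi\)-stable ideal of \(\C_G\) is generated by the objects \(f^*f_*M\) with \(M\) in that ideal.
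So \(\mathcal K\mapsto\mathcal K'\) is a bijection onto the \(\Pi\)-stable ideals.
The same argument applies to thick tensor ideals of compact objects.

Define the support of \(M\in\mathcal T[1/N]\) to be the image of \(\Supp(f^*M)\) in \(X_G[1/N]\).
By theorem~\ref{thm:strat}, this support classifies the localizing tensor ideals of \(\mathcal T[1/N]\).
By \cite[thm.~5.2]{Bal05}, it identifies \(X_G[1/N]\) with the Balmer spectrum.

Base change from \(\TMF(3)[1/2]\) or \(\TMF(4)[1/3]\) to \(\TMF(12)\) is conservative.
It takes \(\Gamma_x\) to the sum of the \(\Gamma_{x'}\) with \(x'\) over \(x\), as one checks on abelian subgroups.
So the supports for \(N=3\) and \(N=4\) agree over \(X_G[1/12]\), and define a support with values in \(X_G\).

By Mayer--Vietoris, an object \(M\) lies in a localizing tensor ideal if and only if \(M[1/2]\) and \(M[1/3]\) do.
This gives the classification for \(\mathcal T\).
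The Balmer spectra of the finite localizations \(\mathcal T[1/2]\) and \(\mathcal T[1/3]\) form an open cover of \(\Spc(\mathcal T^\omega)\).
The two homeomorphisms are determined by supports, so they glue to a homeomorphism \(X_G\cong\Spc(\mathcal T^\omega)\).

Finally, let \(\F\) be a family.
By theorem~\ref{thm:completion} for \(N=3\) and \(N=4\), the support of \(\TMF_G\wedge E\F_+\) is the set of points of \(X_G\) with support in \(\F\).
So the modules killed by \(\widetilde{E\F}\) are exactly those supported in this set, and the two recollements agree.
\end{proof}

\begin{thebibliography}{AHJM88}
\bibitem[AHJM88]{AHJM88} J. F. Adams, J.-P. Haeberly, S. Jackowski, J. P. May, \emph{A generalization of the Atiyah--Segal completion theorem}, Topology 27 (1988).
\bibitem[AS69]{AS69} M. F. Atiyah, G. B. Segal, \emph{Equivariant \(K\)-theory and completion}, J. Differential Geom. 3 (1969).
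\bibitem[Bal05]{Bal05} P. Balmer, \emph{The spectrum of prime ideals in tensor triangulated categories}, J. Reine Angew. Math. 588 (2005).
\bibitem[BCHNP25]{BCHNP} T. Barthel, N. Castellana, D. Heard, N. Naumann, L. Pol, \emph{Quillen stratification in equivariant homotopy theory}, Invent. Math. 239 (2025).
\bibitem[BDL26]{BDL26} W. Balderrama, J. M. Davies, S. Linskens, \emph{Ambidextrous global spectra and tempered cohomology}, preprint (2026).
\bibitem[BHS23]{BHS23} T. Barthel, D. Heard, B. Sanders, \emph{Stratification in tensor triangular geometry with applications to spectral Mackey functors}, Camb. J. Math. 11 (2023).
\bibitem[BIK11]{BIK11} D. Benson, S. B. Iyengar, H. Krause, \emph{Stratifying triangulated categories}, J. Topol. 4 (2011).
\bibitem[DS16]{DS16} I. Dell'Ambrogio, D. Stanley, \emph{Affine weakly regular tensor triangulated categories}, Pacific J. Math. 285 (2016).
\bibitem[GKV95]{GKV95} V. Ginzburg, M. Kapranov, E. Vasserot, \emph{Elliptic algebras and equivariant elliptic cohomology}, arXiv:q-alg/9505012.
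\bibitem[GLP24]{GLP24} D. Gepner, S. Linskens, L. Pol, \emph{Global 2-rings and genuine refinements}, arXiv:2407.05124.
\bibitem[GM23]{GM23} D. Gepner, L. Meier, \emph{On equivariant topological modular forms}, Compos. Math. 159 (2023).
\bibitem[Gro07]{Gro07} I. Grojnowski, \emph{Delocalised equivariant elliptic cohomology}, in: Elliptic cohomology, London Math. Soc. Lecture Note Ser. 342 (2007).
\bibitem[Kol12]{Kol12} J. Koll\'ar, \emph{Quotients by finite equivalence relations}, in: Current developments in algebraic geometry, MSRI Publ. 59 (2012).
\bibitem[KP26]{KP26} N. Konovalov, A. Prikhodko, \emph{Local coefficients for genuine equivariant cohomology I}, arXiv:2609.23749.
\bibitem[LMN26]{LMN26} S. Linskens, L. Meier, F. Neugebauer, \emph{Classifying equivariant cohomology theories via spectral algebraic geometry}, arXiv:2612.04143.
\bibitem[LNP25]{LNP25} S. Linskens, D. Nardin, L. Pol, \emph{Global homotopy theory via partially lax limits}, Geom. Topol. 29 (2025).
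\bibitem[Lur09]{Lur09} J. Lurie, \emph{A survey of elliptic cohomology}, in: Algebraic topology, Abel Symp. 4 (2009).
\bibitem[Lur17]{HA} J. Lurie, \emph{Higher Algebra} (2017).
\bibitem[Lur19]{Ell3} J. Lurie, \emph{Elliptic cohomology III: Tempered cohomology} (2019).
\bibitem[Mat15]{Mat15} A. Mathew, \emph{A thick subcategory theorem for modules over certain ring spectra}, Geom. Topol. 19 (2015).
\bibitem[Mei22]{Mei22} L. Meier, \emph{Integral equivariant elliptic cohomology} (joint work with D. Gepner), extended abstract (2022).
\bibitem[MM15]{MM15} A. Mathew, L. Meier, \emph{Affineness and chromatic homotopy theory}, J. Topol. 8 (2015).
\bibitem[MNN17]{MNN17} A. Mathew, N. Naumann, J. Noel, \emph{Nilpotence and descent in equivariant stable homotopy theory}, Adv. Math. 305 (2017).
\bibitem[Nee92]{Nee92} A. Neeman, \emph{The connection between the \(K\)-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).
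\bibitem[Qui71]{Qui71} D. Quillen, \emph{The spectrum of an equivariant cohomology ring I, II}, Ann. of Math. 94 (1971).
\bibitem[Sch18]{Sch18} S. Schwede, \emph{Global homotopy theory}, Cambridge University Press (2018).
\bibitem[Seg68]{Seg68} G. Segal, \emph{The representation ring of a compact Lie group}, Publ. Math. IH\'ES 34 (1968).
\bibitem[Tok26]{Tok26} L. Tokic, \emph{A family completion theorem for tempered cohomology}, arXiv:2608.02390.
\end{thebibliography}

\end{document}
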